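\documentclass[12pt]{article}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\hc}{h_{\mathrm{crit}}}

\begin{document}

\title{The Szpiro Problem for the Space of Morphisms on $\mathbb{P}^{n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
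\maketitle

\section{Introduction and the Statement of the Inequality}

\noindent A morphism $\varphi:\mathbb{P}^{n}\to\mathbb{P}^{n}$ of degree $d\geq 2$ is given by a lift $F=(F_{0},\ldots,F_{n})$, consisting of forms of degree $d$ whose resultant $\Res(F)$ is nonzero. Such morphisms make up an affine variety $\Hom_{d}^{n}$. Its quotient by conjugation is the moduli space $\mathrm{M}_{d}^{n}$, which geometric invariant theory compactifies to a projective variety $\mathrm{M}_{d}^{n,ss}$. We fix $n\geq1$ and $d\geq2$, and work in characteristic zero.

\medskip Let $C$ be a smooth complete curve of genus $g$ over an algebraically closed field, and let $K$ be its function field. A morphism defined over $K$ determines a map $C\to\mathrm{M}_{d}^{n,ss}$, and is called isotrivial if this map is constant. We start from two prior results. The first is due to \cite{Sil98}, \cite{PST}, and \cite{Lev1}, and the second is the semistable reduction theorem of Levy \cite{Lev2}.

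\begin{thm}\label{finite}Every point of $\Hom_{d}^{n}$ is stable for the action of $\SL(n+1)$, and has finite stabilizer in $\PGL(n+1)$.\end{thm}

\begin{thm}\label{SSR}Let $\varphi\in\Hom_{d}^{n}(K)$. Over some finite cover $D\to C$, a conjugate of $\varphi$ extends to a rational self-map $\Phi$ of a $\mathbb{P}^{n}$-bundle $\mathbf{P}(\mathcal{E})$ that is semistable on every fiber.\end{thm}

The degree of the resultant divisor of $\Phi$, divided by the degree of $D\to C$, depends only on $\varphi$. We call it the \textbf{height} $h(\varphi)$. It is the stable form of the degree of the minimal resultant, and it vanishes exactly when $\varphi$ is isotrivial. We say $\varphi$ has \textbf{good reduction} at a place $v$ if some conjugate of it over the completion $K_{v}$ has an integral lift with unit resultant.

\medskip The resultant plays the part of the discriminant of an elliptic surface, for which we have Szpiro's inequality \cite{Szp}:

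\begin{thm}If a non-isotrivial semistable elliptic surface over $C$ has $s$ singular fibers, then its discriminant has degree at most $6(2g-2+s)$.\end{thm}

Szpiro, Tepper, and Williams \cite{STW} asked for a dynamical version. They showed that the literal translation is false already for quadratic maps on $\mathbb{P}^{1}$, and suggested that the critical points have to enter the statement.

\medskip The critical locus has a canonical height of its own,
\[
\hc(\varphi)=\lim_{j\to\infty}d^{-nj}\hgt\left(\varphi^{j}_{*}\Crit(\varphi)\right),
\]
where the height of a divisor is the projective height of its defining form. Over $\overline{\mathbb{Q}}$, Ingram \cite{Ing} proved Silverman's conjecture that for $n=1$ this height is comparable to a height on the moduli space, away from the flexible Latt\`es maps. Gauthier, Taflin, and Vigny \cite{GTV} proved the comparison for every $n$, on a dense open subset of $\mathrm{M}_{d}^{n}$. Something must be excluded, since a Latt\`es family has positive height and zero critical height.

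\medskip Thus neither the number of bad fibers nor the critical height bounds $h(\varphi)$. We will show that their sum does, in every dimension and with no maps excluded. Write $t^{+}=\max(t,0)$.

\begin{thm}\label{main}There is a constant $A=A(n,d)$ such that, for every curve $C$ and every $\varphi\in\Hom_{d}^{n}(K)$ with $s$ places of bad reduction,
\[
h(\varphi)\leq A\left(\hc(\varphi)+(2g-2+s)^{+}\right).
\]
\end{thm}

The critical height vanishes for postcritically finite maps. Over $\mathbb{C}$, it vanishes exactly for the families without bifurcations \cite{BBD}, \cite{GV}. For all of these, Szpiro's inequality therefore holds in its original shape, as it does for abelian varieties \cite{Fal}:

\begin{cor}If $\hc(\varphi)=0$, then $h(\varphi)\leq A(2g-2+s)^{+}$. In particular, if $\varphi$ is not isotrivial, then it has at least three bad fibers when $g=0$ and at least one when $g=1$.\end{cor}

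Theorem~\ref{main} also restricts the bundles in Theorem~\ref{SSR}, which are the main subject of \cite{Lev2}:

\begin{cor}\label{bundle}Suppose $C=\mathbb{P}^{1}$, and $\varphi$ has a semistable model on $\mathbf{P}(\mathcal{O}(e_{0})\oplus\ldots\oplus\mathcal{O}(e_{n}))$ with $s$ degenerate fibers. Then
\[
(d-1)d^{n}\max_{i,j}|e_{i}-e_{j}|\leq A\left(\hc(\varphi)+(s-2)^{+}\right).
\]
\end{cor}

The proof of Theorem~\ref{main} rests on a set of invariants finer than the multipliers. We regard the lift $F$ as a self-map of $\mathbb{A}^{n+1}$, and let $J=\det DF$.

\begin{defn}Let $x\neq0$ be a point of exact period $q$ for $F$, over the algebraic closure. Put
\[
\lambda(x)=\det DF^{q}(x),\qquad\Delta(x)=\det\left(DF^{q}(x)-1\right).
\]
The point and its cycle are \textbf{regular} if $\lambda(x)\Delta(x)\neq0$. The \textbf{Jacobian coordinates of level $m$} of $\varphi$ are the values $J(x)$ at the regular points of period at most $m$. We say $\varphi$ has \textbf{$m$-good reduction} at $v$ if it has good reduction, and $\lambda(x)$ and $\Delta(x)$ are units for all such points over $\overline{K}_{v}$.\end{defn}

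The product of the $J(x)$ along a cycle is $\lambda(x)$, which is $d^{q}$ times the determinant of $D\varphi^{q}$. By McMullen's theorem \cite{McM}, when $n=1$ these products determine $\varphi$ up to finitely many choices, unless it is a flexible Latt\`es map. The individual factors determine every map up to finitely many choices, and in fact much less than their exact values is needed:

\begin{thm}\label{level}There are constants $m=m(n,d)$ and $A'=A'(n,d)$ such that:
\begin{enumerate}
\item If $k$ is algebraically closed and $\Gamma_{0}\subseteq k^{*}$ is a finitely generated group, then only finitely many points of $\mathrm{M}_{d}^{n}(k)$ have all their Jacobian coordinates of level $m$ in $\Gamma_{0}$.
\item If $L$ is a number field and $S$ is a finite set of primes, then the morphisms in $\Hom_{d}^{n}(L)$ with $m$-good reduction outside $S$ fall into finitely many $\overline{L}$-conjugacy classes.
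\item If $\varphi\in\Hom_{d}^{n}(K)$ has $m$-good reduction outside $s_{m}$ points of $C$, then $h(\varphi)\leq A'(2g-2+s_{m})^{+}$.
\end{enumerate}\end{thm}

Part 3 is a Szpiro inequality with a larger conductor and no correction term, and part 2 is the matching Shafarevich theorem. For $n=1$, Shafarevich theorems for various strengthened notions of good reduction are proven in \cite{ST}, \cite{Pet}, \cite{SW}, and \cite{Sil18}. For higher $n$, Juul, Krieger, Looper, and Mavraki \cite{JKLM} prove one for maps equipped with a large set of points satisfying general position conditions modulo every prime outside $S$. Part 2 imposes no condition of general position.

\medskip The same method applies to transcendental families. Following \cite{BBD}, we call a holomorphic family \textbf{dynamically stable} if the repelling cycles in the support of the equilibrium measure move holomorphically and remain repelling; see \cite{BB} for equivalent conditions.

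\begin{thm}\label{entire}All the members of a dynamically stable holomorphic family $\mathbb{C}\to\Hom_{d}^{n}(\mathbb{C})$ are conjugate.\end{thm}

\begin{rem}The constants $A$, $A'$, and $m$ come from a compactness argument, and we do not compute them. Over number fields we obtain only finiteness. The analog of Theorem~\ref{main} there, applied to Latt\`es maps, would contain a weak form of Szpiro's conjecture.\end{rem}

In section~\ref{recap} we describe the two heights and the basic properties of the Jacobian coordinates. In section~\ref{ex} we compute examples, and deduce Corollary~\ref{bundle}. Section~\ref{rigid} contains the rigidity theorem behind all of our results. In section~\ref{local} we relate the critical height to multipliers one place at a time, and in section~\ref{global} we prove Theorem~\ref{main} and part 3 of Theorem~\ref{level}. The remaining statements are proven in section~\ref{other}.

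\section{A Description of the Heights and the Jacobian Coordinates}\label{recap}

\noindent The group $\GL(n+1)$ acts on lifts by conjugation. A scalar matrix multiplies $F$ by a $(d-1)$st power, so over an algebraically closed field any two lifts of conjugate morphisms are conjugate. If $F'=BFB^{-1}$, then $J_{F'}(Bx)=J_{F}(x)$. Hence the Jacobian coordinates, like $\lambda$ and $\Delta$, depend only on the class of $\varphi$.

\medskip For $v\in C$ we normalize $\log|\cdot|_{v}=-\operatorname{ord}_{v}$. The norm $\|\cdot\|$ of a vector, matrix, or polynomial is the largest absolute value of its entries or coefficients. If $b$ lies in a finite extension $L$ of $K$, then
\[
\hgt(b)=\frac{1}{[L:K]}\sum_{v\in C}\ \sum_{L\hookrightarrow\overline{K}_{v}}\log^{+}|b|_{v}.
\]

The ring of $\SL(n+1)$-invariants of $F$ is finitely generated. So for suitable $a\geq1$, a basis $I_{1},\ldots,I_{w}$ over $\mathbb{Q}$ of the invariants of degree $a\deg\Res$ embeds $\mathrm{M}_{d}^{n,ss}$ in projective space. The functions $u_{l}=I_{l}/\Res^{a}$ are then $\GL(n+1)$-invariant, and $\mathbf{u}=(u_{1},\ldots,u_{w})$ separates the conjugacy classes of morphisms.

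\medskip By Theorem~\ref{SSR}, over a finite extension of $K_{v}$ we can conjugate $F$ so that $\|F\|=1$ and its reduction is semistable. Then $\max|I_{l}(F)|=1$, so the contribution of $v$ to $h(\varphi)$ is
\[
\rho_{v}=-\log|\Res(F)|_{v}=\frac{1}{a}\log\max_{l}|u_{l}(F)|_{v}.
\]
Summing over $v$, we obtain
\begin{equation}\label{hu}
a\,h(\varphi)\leq\sum_{l}\hgt\left(u_{l}(F)\right).
\end{equation}

Put $\kappa=d^{n+1}$ and $\nu=\deg J=(n+1)(d-1)$. The polynomial ring in $x_{0},\ldots,x_{n}$ is free of rank $\kappa$ over the subring generated by the $F_{i}$. A form $P$ therefore has a norm
\[
\Nm P(y)=\prod_{F(x)=y}P(x),
\]
with preimages counted with multiplicity, which is a form of degree $d^{n}\deg P$. The divisor of $\Nm^{j}J$ is $d^{j}\varphi^{j}_{*}\Crit(\varphi)$. Thus
\begin{equation}\label{chi}
\hc(\varphi)=\sum_{v}\chi_{v},\qquad\chi_{v}=\lim_{j\to\infty}\kappa^{-j}\log\|\Nm^{j}J\|_{v}.
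\end{equation}
Conjugating $F$ over $\overline{K}_{v}$ composes $\Nm^{j}J$ with a fixed linear map, which changes $\log\|\Nm^{j}J\|_{v}$ by $O(d^{nj})$ and does not affect the limit. We will see in Lemma~\ref{pot} that the limit exists, that $0\leq\chi_{v}\leq\nu\rho_{v}$, and that every term of the sequence is zero when $\|F\|_{v}=|\Res(F)|_{v}=1$. The last fact justifies exchanging the sum and the limit in (\ref{chi}).

\medskip The Jacobian coordinates have the following integrality property, valid in any residue characteristic.

\begin{lem}\label{unit}Let $\varphi$ have good reduction over a complete discretely valued field, and let $x$ be a periodic point of $F$ for which $\lambda(x)$ and $\Delta(x)$ are units. Then $J(x)$ is a unit, and lies in an unramified extension.\end{lem}

\begin{proof}By invariance, we may take $F$ to be integral over the base field, with unit resultant. Then $\|F(y)\|=\|y\|^{d}$ for all $y$, so $\|x\|=1$. The values of $J$ along the cycle are integral and have product $\lambda(x)$, so they are units. Since $\Delta(x)$ is a unit, $x$ reduces to a simple solution of $F^{q}(y)=y$. By Hensel's lemma, $x$ is defined over an unramified extension.\end{proof}

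We will need enough cycles to avoid any given hypersurface.

\begin{defn}A set $\mathcal{P}$ of cycles of $F$ is \textbf{thick} if for every nonzero polynomial $E$, not necessarily homogeneous, some cycle in $\mathcal{P}$ contains no zero of $E$. We write $x\in\mathcal{P}$ if the cycle of $x$ is in $\mathcal{P}$.\end{defn}

A thick set remains thick after we remove the cycles meeting a fixed hypersurface.

\begin{lem}\label{thick}If, for infinitely many $q$, the set $\mathcal{P}$ contains at least $\kappa^{q}/2$ fixed points of $F^{q}$, then it is thick. In particular, the set of regular cycles is thick.\end{lem}

\begin{proof}The $n+1$ equations $F^{q}(x)=x$ have degree $d^{q}$ and finitely many solutions. So $n$ general linear combinations of them cut the hypersurface $E=0$ in a finite set, of size at most $d^{nq}\deg E$. Hence at most $qd^{nq}\deg E$ fixed points of $F^{q}$ have a zero of $E$ in their cycle. This is less than $\kappa^{q}/2$ for large $q$.

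\medskip For the last claim we may assume $F$ is defined over $\mathbb{C}$. By a theorem of Briend and Duval \cite{BD}, $\varphi^{q}$ has $(1+o(1))d^{nq}$ repelling fixed points. Each lifts to $d^{q}-1$ fixed points $x$ of $F^{q}$. The eigenvalues of $DF^{q}(x)$ are $d^{q}$ and those of $D\varphi^{q}$, so these points are regular.\end{proof}

\section{Examples of Heights and Jacobian Coordinates}\label{ex}

\noindent Let $\varphi$ be a polynomial in one variable, with lift $F=(y^{d}\varphi(x/y),y^{d})$. A periodic point $z\in\mathbb{A}^{1}$ lifts to the periodic point $(z,1)$, where $J=d\varphi'(z)$. For $z^{2}+c$ this is $4z$, and Lemma~\ref{unit} is a relative of the construction of dynamical units in \cite{MS}.

\medskip The polynomial $z^{d}+t^{N}$ has good reduction away from $t=\infty$, while its height is a positive constant times $N$. So the critical height cannot be dropped from Theorem~\ref{main}.

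\medskip Now let $\varphi$ be the Latt\`es map with $\varphi(\wp(z))=\wp(2z)$. Parametrize $\mathbb{A}^{2}$ by $(w,z)\mapsto w\sigma(z)^{2}(\wp(z),1)$, where $\sigma$ is the Weierstrass function. The standard lift acts by $(w,z)\mapsto(w^{4},2z)$, and the area form of $\mathbb{A}^{2}$ pulls back to $w\sigma(2z)\,dw\wedge dz$. Therefore
\[
J=8w^{6}\,\frac{\sigma(4z)}{\sigma(2z)}.
\]
If $z$ is a nonzero torsion point of odd order, then the periodic points above it have $w=\exp(-\eta(z)z)$ up to a root of unity, where $\eta$ is the $\mathbb{R}$-linear quasi-period map. Up to a root of unity we get $J=8\,\mathfrak{k}(4z)/\mathfrak{k}(2z)$, where $\mathfrak{k}(z)=\exp(-\eta(z)z/2)\sigma(z)$ is the Klein form. These quotients are modular units in the sense of Kubert and Lang \cite{KL}. Their product along a cycle telescopes, which is why the multipliers do not see the elliptic curve.

\medskip For the Legendre family, the Latt\`es map has $\hc=0$ and $h>0$. If we pull it back by a cover of $\mathbb{P}^{1}$ branched only over $0$, $1$, and $\infty$, then $h$ is multiplied by the degree of the cover, and $2g-2+s$ is at most that degree. So the second term of Theorem~\ref{main} is needed too, and its linear growth is optimal.

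\medskip Finally, we show how Corollary~\ref{bundle} follows from Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~\ref{bundle}]The claim is unchanged by dualizing $\mathcal{E}$, so let $\mathbf{P}(\mathcal{E})$ parametrize lines. The model is a map $\Sym^{d}\mathcal{E}\to\mathcal{E}\otimes\mathcal{O}(l)$, and its resultant has degree $h(\varphi)=d^{n}\sum_{i}(l-(d-1)e_{i})$. Say $e_{0}$ is the largest of the $e_{i}$. Since $\varphi$ is a morphism, $x_{0}^{d}$ occurs in some $F_{i}$, and its coefficient is a section of $\mathcal{O}(l+e_{i}-de_{0})$. Thus $l\geq(d-1)e_{0}$, and $h(\varphi)\geq(d-1)d^{n}\sum_{i}(e_{0}-e_{i})$.\end{proof}

\section{The Rigidity of the Jacobian Coordinates}\label{rigid}

\noindent In this section $F$ is defined over an algebraically closed field $\Omega$, and $\delta$ is a derivation of $\Omega$. We write $R=\Omega[x_{0},\ldots,x_{n}]$ and $J_{j}=J\circ F^{j}$. The result of applying $\delta$ to the coefficients of a polynomial $P$ is denoted $P^{\delta}$.

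\medskip Our first lemma says that a deformation of $F$ that preserves all the $J_{j}$ is trivial.

\begin{lem}\label{torelli}Let $c\in\Omega^{*}$. If $\delta$ extends to a derivation of the fraction field of $R$ that kills $cJ_{j}$ for every $j\geq0$, then $\delta(\mathbf{u}(F))=0$.\end{lem}

\begin{proof}A column $\theta=(a,\xi_{0},\ldots,\xi_{n})\in R^{n+2}$ acts on $R$ as the derivation
\[
\theta(P)=\nabla P\cdot\theta,\qquad\nabla P=\left(P^{\delta},\frac{\partial P}{\partial x_{0}},\ldots,\frac{\partial P}{\partial x_{n}}\right).
\]
Let $\mathcal{G}\subseteq R^{n+2}$ be the common kernel of the rows $\nabla(cJ_{j})$, and let $\mathcal{G}'$ be the common kernel of the rows $\nabla(cJ_{j})\circ F$. Finitely many rows suffice to define each. Since $F^{*}:R\to R$ is flat, $\mathcal{G}'=\mathcal{G}\otimes_{R,F^{*}}R$. In particular $\mathcal{G}'$ has the same rank as $\mathcal{G}$, and is generated by the columns $\theta\circ F$ with $\theta\in\mathcal{G}$. The chain rule reads
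\[
\nabla(P\circ F)=(\nabla P\circ F)\cdot T,\qquad T=\begin{pmatrix}1&0\\F^{\delta}&DF\end{pmatrix}.
\]
As $\det T=J\neq0$, the matrix $T$ maps $\mathcal{G}$ injectively into $\mathcal{G}'$.

\medskip We claim that $T\mathcal{G}=\mathcal{G}'$. Let $\theta'\in\mathcal{G}'$. Because the ranks agree, we can write $T^{-1}\theta'=\theta/Q$ in lowest terms, with $\theta=(a,\xi)\in\mathcal{G}$ and $Q\in R$. Suppose $p$ is a prime factor of $Q$. Then $p\mid J$, and modulo $p$ we have $\theta\not\equiv0$ and $T\theta\equiv0$. The first row of $T$ gives $a\equiv0$, so $\xi\not\equiv0$ and $DF\cdot\xi\equiv0$.

\medskip Write $cJ=p^{t}Q'$ with $p\nmid Q'$. The equation $\theta(cJ)=0$ gives $tQ'\theta(p)=-p\,\theta(Q')$, so $p\mid\theta(p)$. It follows that $\sum\xi_{i}\,\partial/\partial x_{i}$ induces a nonzero $\Omega$-derivation of $R/p$, which kills $F_{0},\ldots,F_{n}$. But $R/p$ is a domain of characteristic zero, finite over the subalgebra these elements generate, so it has no such derivation. Hence $Q$ is constant, which proves the claim.

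\medskip We now compare gradings. Give $(a,\xi)\in\mathcal{G}$ weight $w$ if $\deg a=w$ and $\deg\xi_{i}=w+1$. Give $(a,\xi)\in\mathcal{G}'$ weight $w$ if $\deg a=w$ and $\deg\xi_{i}=w+d$. Both modules are graded in this way. The isomorphism $T$ preserves weights, while $\theta\mapsto\theta\circ F$ multiplies them by $d$. Each of these two maps carries a minimal homogeneous generating set of $\mathcal{G}$ to one of $\mathcal{G}'$. So the finite set of weights of the generators is invariant under multiplication by $d$, and they are all zero.

\medskip Thus $\mathcal{G}$ is generated by its weight zero part $\mathcal{G}_{0}$. This is a finite-dimensional space of pairs $(a,Bx)$, where $a\in\Omega$ and $B$ is a matrix over $\Omega$. Moreover, there is a linear map $\tau:\mathcal{G}_{0}\to\mathcal{G}_{0}$ such that $T\theta=(\tau\theta)\circ F$, and it preserves the coordinate $a$. Clearing denominators in the given extension of $\delta$ yields an element of $\mathcal{G}$ with $a\neq0$, so $a$ is a nonzero functional on $\mathcal{G}_{0}$. Therefore $1$ is an eigenvalue of $\tau$. An eigenvector $(a,Bx)$ satisfies
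\[
aF^{\delta}=BF-DF\cdot Bx.
\]
The right side is the tangent vector to the $\GL(n+1)$-orbit of $F$ in the direction $B$. The stabilizer of $F$ in $\GL(n+1)$ is finite, by Theorem~\ref{finite} and because the only scalars in it are $(d-1)$st roots of unity. So $a=0$ would force $B=0$. Hence $a\neq0$, and $F^{\delta}$ is tangent to the orbit. Since the $u_{l}$ are invariant and defined over $\mathbb{Q}$, we get $\delta(u_{l}(F))=0$.\end{proof}

Next we pass from the polynomials $J_{j}$ to their values at periodic points. The argument with subsums is the usual one for finding the torus cosets in a variety, as in \cite{Lau}. What the dynamics adds is that we can average over a cycle.

\begin{prop}\label{deriv}Let $\mathcal{P}$ be a thick set of cycles on which $J$ does not vanish. If $\ell(x)=\delta(J(x))/J(x)$ is a rational number for every $x\in\mathcal{P}$, then $\delta(\mathbf{u}(F))=0$.\end{prop}

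\begin{proof}For $\beta\in\mathbb{Q}$ let $\Omega_{\beta}=\{c\in\Omega:\delta c=\beta c\}$. The sum $\mathcal{A}=\bigoplus_{\beta}\Omega_{\beta}$ is direct, and is a subring of $\Omega$.

\medskip Let $t\geq1$ be minimal such that $J_{0},\ldots,J_{t}$ are algebraically dependent over $\Omega$. The ideal of relations among them is generated by an irreducible polynomial $P(y_{0},\ldots,y_{t})$, which involves $y_{t}$. Since $\mathcal{P}$ is Zariski dense, $P$ is up to a scalar the only polynomial of degree at most $\deg P$ vanishing at all the points
\[
y(x)=(J_{0}(x),\ldots,J_{t}(x)),\qquad x\in\mathcal{P}.
\]
These points have coordinates in $\mathcal{A}$, so we can scale $P$ to have coefficients in $\mathcal{A}$. It is then a sum of terms $c_{\alpha\beta}y^{\alpha}$ with $0\neq c_{\alpha\beta}\in\Omega_{\beta}$, indexed by distinct pairs $(\alpha,\beta)$. Choose the scaling with the fewest terms. Then no proper nonempty subsum $Q$ is a multiple of $P$, so $Q(J_{0},\ldots,J_{t})\neq0$. By thickness, there is a cycle $Z$ in $\mathcal{P}$, of length $q$ say, on which none of these finitely many polynomials has a zero.

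\medskip For $x\in Z$, consider the derivation
\[
\delta_{x}:Q\mapsto Q^{\delta}+\sum_{j=0}^{t}\ell(F^{j}(x))\,y_{j}\frac{\partial Q}{\partial y_{j}}.
\]
Each term of $P$ is an eigenvector of $\delta_{x}$, and if its eigenvalue is $\gamma$ then its value at $y(x)$ lies in $\Omega_{\gamma}$. Since $P(y(x))=0$, the terms with any one eigenvalue form a subsum that vanishes at $y(x)$. By the choice of $Z$, all the terms have the same eigenvalue, so $\delta_{x}P\in\mathbb{Q}P$. Averaging over $x\in Z$ gives
\begin{equation}\label{avg}
P^{\delta}+b\sum_{j=0}^{t}y_{j}\frac{\partial P}{\partial y_{j}}\in\mathbb{Q}P,\qquad b=\frac{1}{q}\sum_{x\in Z}\ell(x).
\end{equation}

As $J_{0},\ldots,J_{t-1}$ are algebraically independent, $\delta$ extends to a derivation $\partial$ of the fraction field of $R$ with $\partial J_{j}=bJ_{j}$ for $j<t$. Composition with $F^{i}$ is injective on $R$. So for every $i\geq0$, the polynomial $P$ vanishes at $(J_{i},\ldots,J_{i+t})$ and $\partial P/\partial y_{t}$ does not. If $\partial J_{j}=bJ_{j}$ for all $j<i+t$, then applying $\partial$ to this relation and using (\ref{avg}) gives
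\[
\frac{\partial P}{\partial y_{t}}(J_{i},\ldots,J_{i+t})\cdot(\partial J_{i+t}-bJ_{i+t})=0.
\]
By induction, $\partial J_{j}=bJ_{j}$ for all $j$. Finally, let $c$ be a $q$th root of $\prod_{x\in Z}J(x)^{-1}$. Then $\delta c=-bc$, so $\partial$ kills every $cJ_{j}$, and Lemma~\ref{torelli} applies.\end{proof}

In the applications, the derivation will come from a theorem on unit equations. The following definition isolates what those theorems have in common.

\begin{defn}Let $\Omega'\subseteq\Omega$ be an algebraically closed subfield. A group $\Gamma$ with $\Omega'^{*}\subseteq\Gamma\subseteq\Omega^{*}$ has the \textbf{Borel property} over $\Omega'$ if, whenever $\gamma_{1}+\ldots+\gamma_{t}=0$ with $\gamma_{l}\in\Gamma$ and no proper nonempty subsum vanishes, all the ratios $\gamma_{l}/\gamma_{1}$ lie in $\Omega'$.\end{defn}

\begin{thm}\label{borel}Let $\Gamma$ have the Borel property over $\Omega'$. If $J(x)\in\Gamma$ for all $x$ in a thick set of cycles, then $\mathbf{u}(F)$ has coordinates in $\Omega'$.\end{thm}

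\begin{proof}Choose a maximal subset of $\Gamma$ that is multiplicatively independent modulo $\Omega'^{*}$. By the Borel property, the monomials in this subset are linearly independent over $\Omega'$. So we can extend it to a transcendence basis $\mathcal{B}$ of $\Omega$ over $\Omega'$.

\medskip For $z\in\mathcal{B}$, let $\delta=z\,\partial/\partial z$. Every $\gamma\in\Gamma$ has a positive power equal to a monomial in $\mathcal{B}$ times an element of $\Omega'^{*}$, so $\delta\gamma/\gamma\in\mathbb{Q}$. By Proposition~\ref{deriv}, $\delta$ kills $\mathbf{u}(F)$. The common kernel of these derivations is $\Omega'$.\end{proof}

\begin{cor}\label{uniform}There is an $m=m(n,d)$ such that, whenever $\Gamma$ has the Borel property over $\Omega'$ and contains the Jacobian coordinates of level $m$ of $F$, the point $\mathbf{u}(F)$ has coordinates in $\Omega'$.\end{cor}

\begin{proof}Suppose there is a counterexample for each $m$, and let $(\Omega,\Omega',\Gamma,F)$ be their ultraproduct along a nonprincipal ultrafilter. For each number of terms, the Borel property is a first-order statement, so it holds for $\Gamma$. A regular point of $F$ of period $q$ is represented by regular points of period $q$ in almost all the factors, and almost all the factors have $m\geq q$. So $J(x)\in\Gamma$ for every regular $x$. Yet some $u_{l}(F)$ lies outside $\Omega'$, contrary to Lemma~\ref{thick} and Theorem~\ref{borel}.\end{proof}

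\section{The Local Case}\label{local}

\noindent To use Lemma~\ref{unit}, we need $\lambda(x)$ and $\Delta(x)$ to have few zeros when the critical height is small. For $n=1$, bounds for multipliers in terms of the critical height are a main step of \cite{Ing}; see also \cite{FRL} for the non-archimedean theory on the line. We prove what we need directly, by working on the tree of preimages of a generic point.

\medskip Throughout this section, $F$ is defined over a complete discretely valued field $k$ of residue characteristic zero, and $\|F\|=1$. Put $\rho=-\log|\Res(F)|$. Implied constants depend only on $n$ and $d$, unless a subscript says otherwise.

\medskip Let $E$ be the completion of $k(\zeta_{0},\ldots,\zeta_{n})$ for the Gauss norm, and let $\zeta=(\zeta_{0},\ldots,\zeta_{n})$, so that $|P(\zeta)|=\|P\|$ for every polynomial $P$ over $k$. For each $i$, the resultant times a power of $x_{i}$ is an integral combination of $F_{0},\ldots,F_{n}$ \cite{Jou}. Hence $\|F(x)\|\geq e^{-\rho}\|x\|^{d}$. It follows that the ball
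\[
\mathbb{B}=\{x\in\overline{E}^{\,n+1}:\|x\|\leq e^{\rho}\}
\]
contains its own preimage, as well as every periodic point.

\medskip Let $\mathcal{T}\subseteq\mathbb{B}$ be the set of iterated preimages of $\zeta$, including $\zeta$ itself. Each point of $\mathcal{T}$ is generic over $k$, so it has $\kappa$ distinct preimages. If $F^{j}(\xi)=\zeta$, we say $\xi$ has depth $j$, and define
\[
M(\xi)=\log|\det DF^{j}(\xi)|+(n+1)\rho.
\]
This function controls how fast polynomials vary near $\xi$, through inequalities of Bernstein and Izumi type:

\begin{lem}We have $M\geq0$ on $\mathcal{T}$. For every nonzero polynomial $P$ over $k$, every $\xi\in\mathcal{T}$, and every $x\in\mathbb{B}$,
\begin{align}
\left|\frac{\partial P}{\partial x_{i}}(\xi)\right|&\leq e^{M(\xi)-\rho}\,|P(\xi)|,\label{bern}\\
\log|P(x)|&\leq\log|P(\xi)|+M(\xi)\deg P.\label{izumi}
\end{align}
\end{lem}

\begin{proof}Let $\partial=\partial/\partial\zeta_{i}$. We first show that $|\partial b|\leq|b|$ for all $b\in\overline{E}$. The derivation $\partial$ preserves the ring of integers of $E$, and hence that of any unramified extension. It kills a uniformizer $\varpi$ of $k$, which is also a uniformizer of $E$. In residue characteristic zero, a finite extension of $E$ is obtained from an unramified extension $E_{1}$ by adjoining a uniformizer $\pi$ such that $\pi^{t}/\varpi$ is a unit of $E_{1}$. Then $\partial\pi/\pi$ is integral, so $\partial$ preserves the ring of integers of $E_{1}(\pi)$. Every nonzero element of this field is a unit times a power of $\pi$, which proves the bound.

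\medskip Let $\xi$ have depth $j$. The entries of $DF^{j}(\xi)^{-1}$ are the $\partial\xi_{l}/\partial\zeta_{i}$, so they have absolute value at most $e^{\rho}$. Taking the determinant gives $M(\xi)\geq0$, and Cramer's rule gives $\|DF^{j}(\xi)\|\leq e^{M(\xi)-\rho}$. The gradient of $P$ at $\xi$ is the row $(\partial P(\xi)/\partial\zeta_{i})_{i}$ times $DF^{j}(\xi)$, which proves (\ref{bern}). For (\ref{izumi}), expand $P(x)$ in a Taylor series at $\xi$, apply (\ref{bern}) repeatedly, and note that $\|x-\xi\|\leq e^{\rho}$.\end{proof}

Let $\Lambda$ be the operator that averages a function over the $\kappa$ preimages of a point. Put
\[
\psi_{i}=\Lambda^{i}\log|J|=\kappa^{-i}\log|\Nm^{i}J|.
\]
For $\xi\neq\zeta$ we have $M(\xi)=M(F(\xi))+\log|J(\xi)|$. Therefore, on $\mathcal{T}$,
\begin{equation}\label{Mt}
M_{t}:=\Lambda^{t}M=M+\psi_{1}+\ldots+\psi_{t}\geq0.
\end{equation}

\begin{lem}\label{pot}The limit $\chi=\lim\psi_{i}(\zeta)$ exists, and $0\leq\chi\leq\nu\rho$. For all $\xi\in\mathcal{T}$ and $i\geq0$,
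\begin{equation}\label{two}
-\nu d^{-i}M(\xi)\leq\psi_{i}(\xi)\leq\chi+O(d^{-i}\rho).
\end{equation}
\end{lem}

\begin{proof}Let $\overline{\psi}_{i}$ be the supremum of $\psi_{i}$ on $\mathbb{B}$. We have $\overline{\psi}_{0}\leq\nu\rho$, and $\overline{\psi}_{i+1}\leq\overline{\psi}_{i}$ because $\mathbb{B}$ contains its preimage. Since $\Nm^{i}J$ has degree $\nu d^{ni}$, inequality (\ref{izumi}) gives
\begin{equation}\label{low}
\psi_{i}(\xi)\geq\overline{\psi}_{i}-\nu d^{-i}M(\xi).
\end{equation}
At the points of depth at most $1$ we have $M=O(\rho)$. Averaging (\ref{low}) over the points of depth $1$, we get
\[
\overline{\psi}_{i+1}\geq\psi_{i+1}(\zeta)\geq\overline{\psi}_{i}-O(d^{-i}\rho).
\]
So $\overline{\psi}_{i}$ and $\psi_{i}(\zeta)$ have a common finite limit $\chi$, and $\chi\leq\overline{\psi}_{i}\leq\chi+O(d^{-i}\rho)$. Dividing (\ref{Mt}) at $\zeta$ by $t$ and letting $t\to\infty$ shows that $\chi\geq0$. The lower bound in (\ref{two}) now follows from (\ref{low}).\end{proof}

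In particular, if $\rho=0$ then $M(\zeta)=0$ and all the $\psi_{i}(\zeta)$ vanish, as claimed in section~\ref{recap}.

\medskip Fix $i_{0}=i_{0}(n,d)\geq1$ such that $\nu\sum_{i>i_{0}}d^{-i}\leq1/2$, and define
\[
G=\prod_{i=1}^{i_{0}}(\Nm^{i}J)^{\kappa^{i_{0}-i}},\qquad\Psi=\kappa^{-i_{0}}\log|G|=\psi_{1}+\ldots+\psi_{i_{0}}.
\]
The form $G$ makes sense over any field, and cuts out the first $i_{0}$ images of the critical locus. Like $J(x)$, the value $G(x)$ is unchanged when we conjugate $F$ and move $x$ accordingly.

\begin{prop}\label{growth}For every periodic point $x$ of $F$ and every $r\geq1$,
\[
\log\|DF^{r}(x)\|+2\Psi(x)\leq O(\rho)+O_{r}(\chi).
\]
\end{prop}

\noindent The point is that the coefficient of $\rho$ does not depend on $r$.

\begin{proof}Let $Q$ be a nonzero entry of the matrix $DF^{r}$, and let $P=G^{2}Q^{\kappa^{i_{0}}}$. We have to bound $\kappa^{-i_{0}}\log|P(x)|$. Choose $l\geq r$ with $d^{l}\geq\deg P$, and then $t\geq i_{0}$ with $d^{t}\geq\kappa^{l}$. Both can be taken to depend only on $n$, $d$, and $r$.

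\medskip We first bound $P$ on the tree. By (\ref{Mt}), (\ref{two}), and the choice of $i_{0}$, we have $M_{t}\geq M/2+\Psi$. If $\xi$ has depth at least $r$, then $F^{r}(\xi)\in\mathbb{B}$, so (\ref{bern}) applied to the components of $F^{r}$ gives $\log|Q(\xi)|\leq M(\xi)$. For such $\xi$, therefore,
\begin{equation}\label{tree}
\kappa^{-i_{0}}\log|P(\xi)|\leq M(\xi)+2\Psi(\xi)\leq2M_{t}(\xi).
\end{equation}

Next we show that a single fiber of $F^{l}$ controls $P(x)$. The $j$th elementary symmetric function of the values of $P$ on $F^{-l}(y)$ is a polynomial $E_{j}(y)$ over $k$. Its degree is at most $j\deg P/d^{l}\leq j$. Take any $\eta\in\mathcal{T}$, and let $\beta$ be the maximum of $|P|$ on $F^{-l}(\eta)$. Then $|E_{j}(\eta)|\leq\beta^{j}$, so by (\ref{izumi}) we have $|E_{j}(F^{l}(x))|\leq(\beta e^{M(\eta)})^{j}$. Since $P(x)$ is a root of the monic polynomial with coefficients $\pm E_{j}(F^{l}(x))$, we get $|P(x)|\leq\beta e^{M(\eta)}$.

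\medskip Let $\mu$ be the infimum of $M_{t}$ on $\mathcal{T}$, and define
\[
W(\eta)=M(\eta)+\sum_{F^{l}(\xi)=\eta}\left(M_{t}(\xi)-\mu\right).
\]
Every summand is nonnegative. Combining the last paragraph with (\ref{tree}), we obtain
\begin{equation}\label{W}
\kappa^{-i_{0}}\log|P(x)|\leq2\mu+2W(\eta)\qquad\text{for all }\eta\in\mathcal{T}.
\end{equation}

It remains to bound $\mu$ and the infimum of $W$. By (\ref{Mt}) and (\ref{two}),
\[
\mu\leq M_{t}(\zeta)\leq O(\rho)+t\chi,\qquad\Lambda^{t+l}M_{t}-M_{t}=\sum_{i=t+1}^{2t+l}\psi_{i}\leq(t+l)\chi+O(d^{-t}\rho).
\]
Let $\epsilon>0$, and choose $\omega\in\mathcal{T}$ with $M_{t}(\omega)\leq\mu+\epsilon$. Since $W=M+\kappa^{l}\Lambda^{l}(M_{t}-\mu)$,
\[
\inf W\leq\Lambda^{t}W(\omega)\leq\mu+\epsilon+\kappa^{l}\left(\epsilon+(t+l)\chi+O(d^{-t}\rho)\right).
\]
Letting $\epsilon\to0$ and using $\kappa^{l}d^{-t}\leq1$, we get $\inf W\leq O(\rho)+O_{r}(\chi)$. The proposition follows from (\ref{W}).\end{proof}

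We now return to the function field $K$.

\begin{cor}\label{mult}Let $F$ lift $\varphi\in\Hom_{d}^{n}(K)$, let $x$ be a nonzero point of period $q$ over $\overline{K}$ with $G(x)\neq0$, and let $\alpha$ be an eigenvalue of $DF^{q}(x)$. Then for every integer $b\geq1$,
\[
b\hgt(\alpha)\leq O(h(\varphi))+O_{q,b}(\hc(\varphi)).
\]
\end{cor}

\begin{proof}Let $L=K(x,\alpha)$. For each $v$ and each embedding $L\hookrightarrow\overline{K}_{v}$, apply Proposition~\ref{growth} with $r=qb$ to a conjugate of $F$ with semistable reduction. Both $\alpha^{b}$ and the unit $d^{qb}$ are eigenvalues of $DF^{qb}(x)$, so
\[
b\log^{+}|\alpha|_{v}+2\kappa^{-i_{0}}\log|G(x)|_{v}\leq O(\rho_{v})+O_{q,b}(\chi_{v}).
\]
Sum over all places and embeddings. The terms involving $G(x)$ cancel by the product formula.\end{proof}

\section{The Function Field Case}\label{global}

\noindent We will use the theorem of Brownawell and Masser \cite{BM}, in the following form:

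\begin{thm}\label{BM}For each $t$ there is a constant $B_{t}$ with the following property. Let $S$ be a finite set of points of $C$, and let $\gamma_{1},\ldots,\gamma_{t}\in K$ be $S$-units whose sum is zero, with no proper nonempty subsum equal to zero. Then $\hgt(\gamma_{l}/\gamma_{1})\leq B_{t}(2g-2+|S|)^{+}$ for every $l$.\end{thm}

\noindent When $2g-2+|S|\leq0$ this is elementary, because the $S$-units are then constants or monomials in one coordinate. Call an element of $\overline{K}$ an \textbf{unramified unit} at $v$ if it is a unit at every place above $v$, and generates an extension unramified over $v$. By the Riemann-Hurwitz formula, Theorem~\ref{BM} holds with the same bound for elements of $\overline{K}$ that are unramified units outside $S$.

\medskip To obtain uniform constants, we pass to an ultraproduct of fields with rescaled heights, as in the theory of globally valued fields \cite{BH}. Suppose that for each $i\geq1$ we have a curve $C_{i}$ of genus $g_{i}$ with function field $K_{i}$, a finite set $S_{i}\subseteq C_{i}$, and a number $H_{i}>0$, such that
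\begin{equation}\label{small}
(2g_{i}-2+|S_{i}|)^{+}=o(H_{i}).
\end{equation}
Fix a nonprincipal ultrafilter, and take all limits along it. Let $\Omega$ be the subfield of the ultraproduct of the $\overline{K}_{i}$ represented by sequences $(b_{i})$ with $[K_{i}(b_{i}):K_{i}]$ bounded. This is the algebraic closure of the ultraproduct of the $K_{i}$. Define
\[
\Omega'=\{b\in\Omega:\hgt(b_{i})=o(H_{i})\}.
\]
It is an algebraically closed subfield, because the height of a root of a monic polynomial is at most the sum of the heights of the coefficients. Finally, let $\Gamma\subseteq\Omega^{*}$ be the group of those $b$ for which $b_{i}$ is an unramified unit at all but $o(H_{i})$ points of $C_{i}\setminus S_{i}$.

\begin{lem}\label{almost}The group $\Gamma$ contains $\Omega'^{*}$, and has the Borel property over $\Omega'$.\end{lem}

\begin{proof}Let $b\in\Omega'^{*}$. The minimal polynomial of $b_{i}$ has bounded degree, so its coefficients and its discriminant have height $o(H_{i})$. Away from the poles of the coefficients and the zeros of the constant term and the discriminant, $b_{i}$ is an unramified unit. Hence $b\in\Gamma$.

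\medskip Now let $\gamma_{1}+\ldots+\gamma_{t}=0$ in $\Gamma$, with no vanishing proper subsum. The same is true of the $i$th components for almost all $i$. These components are unramified units outside a set $S_{i}'\supseteq S_{i}$ of size $|S_{i}|+o(H_{i})$. By Theorem~\ref{BM} and (\ref{small}), their ratios have height $o(H_{i})$.\end{proof}

We can now prove Theorem~\ref{main}, which we state again:

\begin{thm}There is a constant $A=A(n,d)$ such that every $\varphi\in\Hom_{d}^{n}(K)$ with $s$ places of bad reduction satisfies $h(\varphi)\leq A(\hc(\varphi)+(2g-2+s)^{+})$.\end{thm}

\begin{proof}If not, then there are morphisms $\varphi_{i}$ over function fields $K_{i}$, with sets of bad places $S_{i}$, such that
\[
H_{i}:=h(\varphi_{i})>i\left(\hc(\varphi_{i})+(2g_{i}-2+|S_{i}|)^{+}\right).
\]
Both summands are nonnegative, so $H_{i}>0$, condition (\ref{small}) holds, and $\hc(\varphi_{i})=o(H_{i})$. Form $\Omega$, $\Omega'$, and $\Gamma$ as above. Lifts of the $\varphi_{i}$ over $K_{i}$ define a map $F$ over $\Omega$ with nonzero resultant.

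\medskip Let $\mathcal{P}$ be the set of regular cycles of $F$ on which $G$ has no zero. It is thick by Lemma~\ref{thick}. Let $x\in\mathcal{P}$ have period $q$, and let $\alpha$ be an eigenvalue of $DF^{q}(x)$. For almost all $i$, the $i$th components of $x$ and $\alpha$ satisfy the hypotheses of Corollary~\ref{mult}. Dividing by $H_{i}$ and passing to the limit, we get
\[
\lim\frac{\hgt(\alpha_{i})}{H_{i}}\leq\frac{O(1)}{b}
\]
for every $b$, so $\alpha\in\Omega'$.

\medskip It follows that $\lambda(x)$ and $\Delta(x)$ lie in $\Omega'^{*}$, and hence in $\Gamma$. So their $i$th components are units above all but $o(H_{i})$ of the places of good reduction. By Lemma~\ref{unit}, $J(x)\in\Gamma$.

\medskip Lemma~\ref{almost} and Theorem~\ref{borel} now show that every $u_{l}(F)$ lies in $\Omega'$. By (\ref{hu}), this says that $H_{i}=o(H_{i})$, a contradiction.\end{proof}

\begin{proof}[Proof of part 3 of Theorem~\ref{level}]Let $m$ be as in Corollary~\ref{uniform}. If no constant $A'$ works, then there are morphisms $\varphi_{i}$ with $m$-good reduction outside sets $S_{i}$, such that $H_{i}=h(\varphi_{i})$ is positive and satisfies (\ref{small}). Form $F$ over $\Omega$ as before. By Lemma~\ref{unit}, its Jacobian coordinates of level $m$ lie in $\Gamma$. By Corollary~\ref{uniform}, every $u_{l}(F)$ lies in $\Omega'$, and (\ref{hu}) gives the same contradiction.\end{proof}

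\section{The Number Field and Holomorphic Cases}\label{other}

\noindent In the remaining cases we only have to replace Theorem~\ref{BM} with its counterpart. The arithmetic one is the finiteness theorem for unit equations; see \cite{ESS}:

\begin{thm}\label{ESS}Let $k$ be a field of characteristic zero, let $\Gamma_{0}\subseteq k^{*}$ be finitely generated, and let $c_{1},\ldots,c_{t}\in k^{*}$. Up to a common factor, the equation $c_{1}\gamma_{1}+\ldots+c_{t}\gamma_{t}=0$ has only finitely many solutions in $\Gamma_{0}$ with no vanishing proper subsum.\end{thm}

\begin{proof}[Proof of parts 1 and 2 of Theorem~\ref{level}]Again let $m$ be as in Corollary~\ref{uniform}. Suppose that $\varphi_{1},\varphi_{2},\ldots$ are pairwise non-conjugate morphisms over $k$, whose Jacobian coordinates of level $m$ lie in $\Gamma_{0}$. Let $\Omega$ be a nonprincipal ultrapower of $k$, let $\Omega'=k$, and let $\Gamma$ be generated by $k^{*}$ and the ultrapower of $\Gamma_{0}$. By Theorem~\ref{ESS}, $\Gamma$ has the Borel property. Corollary~\ref{uniform} applies to the map $F$ defined by lifts of the $\varphi_{i}$, and shows that $\mathbf{u}(F)$ has coordinates in $k$. So $\mathbf{u}$ takes the same value at infinitely many $\varphi_{i}$, a contradiction. This proves part 1.

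\medskip For part 2, note that a fixed point of $F^{q}$ has degree at most $\kappa^{q}$ over $L$. By Lemma~\ref{unit}, the Jacobian coordinates of level $m$ are therefore $S$-units in extensions of $L$ of bounded degree, unramified outside $S$. By the Hermite-Minkowski theorem, all these extensions lie in one number field. Its group of $S$-units is finitely generated, so part 1 applies.\end{proof}

The analytic counterpart is Borel's theorem \cite{Bor}: if a sum of entire functions without zeros vanishes, and no proper subsum does, then the ratios of the functions are constant.

\begin{proof}[Proof of Theorem~\ref{entire}]Since line bundles on $\mathbb{C}$ are trivial, the family $\varphi_{t}$ has a lift $F$ with entire coefficients. Let $\Omega$ be the algebraic closure of the field of meromorphic functions on $\mathbb{C}$, let $\Omega'=\mathbb{C}$, and let $\Gamma$ be the group of entire functions without zeros. By Borel's theorem, $\Gamma$ has the Borel property.

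\medskip The support of the equilibrium measure of $\varphi_{0}$ contains $(1+o(1))d^{nq}$ repelling fixed points of $\varphi_{0}^{q}$ \cite{BD}, \cite{BBD}. By hypothesis, each continues to a holomorphic family of repelling fixed points of $\varphi_{t}^{q}$. Lift it to an entire map $z:\mathbb{C}\to\mathbb{C}^{n+1}\setminus\{0\}$, so that $F^{q}(z)=cz$ with $c\in\Gamma$. Multiplying $z$ by the $(d^{q}-1)$st roots of $c^{-1}$ gives $d^{q}-1$ entire fixed points of $F^{q}$.

\medskip By Lemma~\ref{thick}, the cycles of these points form a thick set. If $x$ is in one of them, then $\lambda(x)$ has no zeros, and it is the product of the entire functions $J(F^{j}(x))$ along the cycle. So $J(x)\in\Gamma$. By Theorem~\ref{borel}, $\mathbf{u}(F)$ is constant.\end{proof}

\end{document}
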